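% Claude. Autonomous unpublished manuscript
\input amstex
\documentstyle{amsppt}
\magnification=\magstep1

\centerline{\bf PROPERTY (T) SUBFACTORS WITHOUT PROPERTY (T) SUBGROUPS}

\topmatter
\abstract
We construct finitely generated ICC groups $\Lambda$ and $\Gamma$ such that $\Lambda$ has property (T), every subgroup of $\Gamma$ with property (T) is finite, and yet $L\Lambda$ is a subfactor of $L\Gamma$. The reduced C$^*$-algebra of $\Lambda$ also embeds into that of $\Gamma$. Any prescribed group with property (T) can be made a quotient of $\Lambda$.
\endabstract
\endtopmatter

\document

\head \S {0. Introduction.} \endhead

This paper is concerned with the origin of {\it property (T) subalgebras} in group von Neumann algebras. Call a countable group {\it Kazhdan} if it has property (T). Connes and Jones defined property (T) for II$_1$ factors, and proved that an ICC group $\Lambda$ is Kazhdan exactly when $L\Lambda$ has property (T) ([CJ85]). Thus every infinite ICC Kazhdan subgroup of a group $\Gamma$ gives a property (T) subfactor of $L\Gamma$. It is natural to ask for a converse:

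\vskip 0.05in
{\it If $L\Gamma$ contains a II$_1$ factor with property (T), must $\Gamma$ contain an infinite Kazhdan subgroup?}
\vskip 0.05in

Several basic results point towards a positive answer. There is no such subfactor when $\Gamma$ has Haagerup's property ([CJ85]). When $\Gamma$ is a wreath product or an amalgamated free product, Popa's deformation/rigidity theory moves a corner of any such subfactor into the algebra of one of the obvious subgroups ([Po06b],[Io07],[IPP08]).

The closest earlier work concerns the relative version of the question, for rigid inclusions in the sense of [Po06a]. De Cornulier found groups, such as $\Bbb Z[\root 3\of 2]^3\rtimes SO_3(\Bbb Z[\root 3\of 2])$, which have relative property (T) with respect to an infinite subset but to no infinite subgroup ([Co06]). Chifan and Ioana proved that the von Neumann algebras of these groups nevertheless have diffuse relatively rigid subalgebras ([CI11]). Those subalgebras are abelian, and owe all their rigidity to the ambient algebra. So this does not decide the question for subalgebras which are rigid by themselves, and to our knowledge that question has remained open.

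We show that the answer is negative, even for subfactors which are themselves group factors, and already at the level of C$^*$-algebras.

\proclaim{0.1 Theorem} Let $H$ be any Kazhdan group (for instance, the trivial group). There exist infinite, finitely generated ICC groups $\Lambda$ and $\Gamma$ such that:

(1) $\Lambda$ has property (T) and admits $H$ as a quotient.

(2) Every subgroup of $\Gamma$ with property (T) is finite.

(3) $L\Lambda$ is isomorphic to a unital subfactor of $L\Gamma$, and $C^*_r(\Lambda)$ is isomorphic to a C$^*$-subalgebra of $C^*_r(\Gamma)$.
\endproclaim

The embedding of C$^*$-algebras is not asserted to be unital.

The proof compares two extensions, $\Sigma$ and $\Lambda$, of the Kazhdan group
$$Q=SO_5(\Bbb Z[1/5])\times S\times H$$
by one and the same nilpotent group. Here $S$ is a congruence subgroup of $SL_3(\Bbb Z)$. The two extensions have the same 2-cocycle, which is built in Section 2 so as to obstruct the lifting of Kazhdan subgroups of $Q$. They differ only in that $S$ acts on a certain tensor factor $\Bbb Z^3$ trivially for $\Sigma$, and in the standard way for $\Lambda$.

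Over the reals this difference is decisive. The group $\Sigma$ acts on a Euclidean space without a fixed point, and we deduce that all its Kazhdan subgroups are finite. The group $\Lambda$ is Kazhdan (Section 3). Over the $5$-adic numbers, on the other hand, $S$ is relatively compact, and the difference disappears once we adjoin a random $5$-adic basis. In Section 4 we realize this random basis inside an action by automorphisms of a compact abelian group, that is, inside a group algebra.

We borrow several ideas. The use of a compact real form to prevent subgroups from being rigid comes from [Co06]. Property (T) for $\Lambda$ is proved by bounded generation, as in [Sh99], starting from [CI11, Theorem 3.1]. In Section 4 we use the familiar cocycle attached to a covering space (see e.g. [PV11]), and the partition of unity formula from the theory of Morita equivalence ([Ri82]).

\head \S {1. Preliminaries.}\endhead

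We first collect the facts about property (T) that we need; see [BHV08]. Kazhdan groups are finitely generated. They form a class closed under quotients, finite direct products and finite index subgroups. A Kazhdan group which is amenable or free is finite. A Kazhdan group acting without inversions on a tree fixes a vertex ([Wa82]). By the Delorme--Guichardet theorem, a countable group is Kazhdan if and only if each of its affine isometric actions on a real Hilbert space has a fixed point, or equivalently, bounded orbits.

The groups $SL_3(\Bbb Z)$ and $\Bbb Z^3\rtimes SL_3(\Bbb Z)$ are Kazhdan. So is the infinite group $SO_5(\Bbb Z[1/5])$, which is a lattice in the rank two group $SO_5(\Bbb Q_5)$ ([Ma80]).

\vskip 0.05in
\noindent
{\bf 1.1 Definition [Co06]} A subset $Y$ of a countable group $\Lambda$ has {\it relative property (T)} in $\Lambda$ if the set $Y\xi$ is bounded, for every affine isometric action of $\Lambda$ on a real Hilbert space and every vector $\xi$.
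\vskip 0.05in

By [Co06, Theorem 1.1], this agrees with the definition in terms of almost invariant vectors. Subsets with relative property (T) are stable under subsets, inverses, conjugation, finite products and homomorphic images.

If a normal subgroup $A$ has relative property (T) in $\Lambda$ and $\Lambda/A$ is Kazhdan, then $\Lambda$ is Kazhdan. Indeed, the $A$-fixed points form a non-empty closed affine subspace on which $\Lambda/A$ acts.

\proclaim{1.2 Theorem [CI11]} Let $A$ be an abelian normal subgroup of a countable group $\Lambda$ such that $\Lambda/A$ is Kazhdan. Then the conjugacy class of any $a\in A$ has relative property (T) in $\Lambda$.
\endproclaim

To be precise, since $\Lambda$ acts on $A$ through a Kazhdan quotient, [CI11, Theorem 3.1(1)] states that the orbit of $a$ has relative property (T) in $A\rtimes\Lambda$. One then applies the homomorphism $A\rtimes\Lambda\to\Lambda$ given by multiplication.

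For a set $Y$ and a prime $p$, let $\Bbb F_p[Y]$ be the space of finitely supported functions $Y\to\Bbb F_p$. The next lemma is a well known application of commensurated subsets (compare [NR98]).

\proclaim{1.3 Lemma} Let a Kazhdan group $\Delta$ act on a countable set $Y$ with all orbits infinite. Then $\Bbb F_p[Y]$ has no non-zero invariant vector, and every $1$-cocycle $b:\Delta\to\Bbb F_p[Y]$ is a coboundary.
\endproclaim
{\it Proof.} The first assertion is clear. For the second, let $\Delta$ act on $Y\times\Bbb F_p$ by $h(y,a)=(hy,a+b(h)(hy))$. Each $h$ changes $Y\times\{0\}$ by a finite set. Hence $\Delta$ preserves the affine Hilbert space $1_{Y\times\{0\}}+\ell^2_{\Bbb R}(Y\times\Bbb F_p)$, and so fixes a function $\xi$ in it.

The set $M=\{\xi>\frac12\}$ is invariant and differs from $Y\times\{0\}$ by a finite set. The points $y$ over which $M$ does not have exactly one element form a finite invariant set, which must be empty. So $M$ is the graph of some $d\in\Bbb F_p[Y]$. Its invariance says that $b(h)=d-hd$, for all $h$.\hfill$\blacksquare$
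\vskip 0.05in

Denote by $\Cal C$ the class of countable groups all of whose Kazhdan subgroups are finite.

\proclaim{1.4 Lemma} (1) If a countable group $\Gamma$ has an amenable normal subgroup $N$ with $\Gamma/N\in\Cal C$, then $\Gamma\in\Cal C$.

(2) Every group in $\Cal C$ embeds into an infinite, finitely generated ICC group in $\Cal C$.
\endproclaim
{\it Proof.} (1) If $\Delta<\Gamma$ is Kazhdan, then $\Delta\cap N$ has finite index in $\Delta$. It is therefore both Kazhdan and amenable, hence finite.

(2) By the fixed point property for trees, $\Cal C$ is closed under free products and HNN extensions. By [HNN49], for any countable group $\Gamma$, some HNN extension $\Gamma'$ of $\Gamma*\Bbb Z*\Bbb Z$ is generated by two elements. The group $\Gamma'*\Bbb Z$ is as required.\hfill$\blacksquare$
\vskip 0.05in

Finally, suppose that $\alpha$ is an action of a group $Q$ on a group $N$, and that $\omega$ is a normalized 2-cocycle on $Q$ with values in the center of $N$. We write $N\times_{\alpha,\omega}Q$ for the set $N\times Q$ with the group law
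$$(n,q)(n',q')=(n\,\alpha_q(n')\,\omega(q,q'),\;qq').$$
We omit $\alpha$ when it is understood. Conjugation by $(1,q)$ induces $\alpha_q$ on the normal subgroup $N$.

\head \S {2. Extensions to which Kazhdan subgroups do not lift.}\endhead

The aim of this section is to build a module $E$ with two opposite features. The submodule $pE$ lies in a translate of a single orbit, which will be our source of rigidity. The quotient $E/pE$ lies in a permutation module, which will rule out Kazhdan subgroups. Tensor products are taken over $\Bbb Z$.

\proclaim{2.1 Theorem} Let $p$ be a prime, $Q$ a countable group and $F<Q$ a free subgroup of infinite rank and infinite index. Then there exist a countable $\Bbb ZQ$-module $E$, an element $x\in E$ and a normalized $2$-cocycle
$$\omega:Q\times Q\to U:=E\otimes(\Bbb Q_p/\Bbb Z_p)$$
with $p\omega=0$, such that:

(1) Every element of $pE$ has the form $fx-x$, with $f\in F$.

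(2) Every Kazhdan subgroup of $U\times_\omega Q$ has finite image in $Q$.

(3) For all $u\in U\setminus\{0\}$, $q\in Q\setminus\{1\}$ and $e\in E\setminus\{0\}$, the sets $Qu$, $(1-q)U$ and $\{e\otimes p^{-k}\mid k\geq 0\}\subset U$ are infinite.
\endproclaim
{\it Proof.} Let $Q$ act diagonally on $Q\times Q$ by left multiplication. Define $\partial:\Bbb Z[Q\times Q]\to\Bbb Z[Q]$ by $\partial(q,q')=q'-q$, and let $Z=\ker\partial$. The sequence
$$0\to Z\to\Bbb Z[Q\times Q]\to\Bbb Z[Q]\to\Bbb Z\to 0$$
is exact and consists of free abelian groups, so it stays exact modulo $p$. Thus $\overline Z:=Z/pZ$ is the kernel of $\partial:\Bbb F_p[Q\times Q]\to\Bbb F_p[Q]$.

\vskip 0.05in
\noindent
{\it The module.} Put $E_0=\Bbb Z[Q]\oplus Z$ and $x=(1,0)\in E_0$. As $E_0$ is countably infinite, we may index a free basis of $F$ as $\{f_b\}_{b\in E_0}$. Consider the module map
$$\varphi:\bigoplus_{b\in E_0}\Bbb Z[Q]\to E_0,\qquad \varphi((r_b)_b)=\sum_b r_b\,(f_bx-x-pb).$$
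Set $E_1=E_0/\text{im}\,\varphi$ and $E=E_1/\bigcap_k p^kE_1$. We keep the notation $x$ for the image of $x$ in $E$. Assertion (1) holds by construction.

Modulo $p$, the map $\varphi$ is the boundary map of the graph with vertex set $Q$ and edges $(q,qf_b)$. This graph is a forest whose components are the cosets $qF$. Hence $\varphi$ is injective modulo $p$, and
$$E/pE=E_1/pE_1\cong\Bbb F_p[Q/F]\oplus\overline Z.\tag a$$

If $e\in E_0$ and $pe=\varphi(r)$, then injectivity modulo $p$ gives $r=pr'$. Since $E_0$ is torsion free, $e=\varphi(r')$. So $E_1$ has no $p$-torsion. It follows that $pe\in p^{k+1}E_1$ implies $e\in p^kE_1$, for $e\in E_1$. Therefore $E$ has no $p$-torsion either. Clearly $\bigcap_kp^kE=0$.

The module $U$ is the direct limit of the modules $E/p^kE$ under multiplication by $p$, and these connecting maps are injective. So $U$ is the increasing union of the submodules $U_k=\{e\otimes p^{-k}\mid e\in E\}$, and
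$$U_k\cong E/p^kE,\qquad U_k/U_{k-1}\cong E/pE,\qquad\forall k\geq 1.\tag b$$
In particular, (a) identifies $\overline Z$ with a direct summand of $U_1$.

\vskip 0.05in
\noindent
{\it The cocycle.} Let $\kappa(q)=(1,q)-(1,1)\in\Bbb F_p[Q\times Q]$, so that $\kappa(1)=0$ and $\partial\kappa(q)=q-1$. Define
$$\omega(q,q')=\kappa(q)+q\kappa(q')-\kappa(qq').$$
Then $\partial\omega(q,q')=0$. Thus $\omega$ is a normalized 2-cocycle with values in $\overline Z\subset U_1$. (It is the reduction modulo $p$ of the classical cocycle with values in a relation module.)

\vskip 0.05in
\noindent
(2) Suppose that a Kazhdan subgroup $\Delta<U\times_\omega Q$ has infinite image in $Q$. Let $\Delta$ act on all $Q$-sets and $Q$-modules through this image. No finite index subgroup of the image is free. Hence all $\Delta$-orbits on $Q/F$, on $Q\times Q$ and on $Q$ are infinite, and Lemma 1.3 applies to these three sets.

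We claim that $H^1(\Delta,E/pE)=0$. By (a) and Lemma 1.3, it suffices to consider a cocycle with values in $\overline Z$. It has the form $h\mapsto hd-d$, with $d\in\Bbb F_p[Q\times Q]$. Then $\partial d\in\Bbb F_p[Q]$ is $\Delta$-invariant, hence zero. So $d\in\overline Z$, as needed.

Write $u(h)\in U$ for the first coordinate of $h\in\Delta$. Since $\Delta$ is finitely generated, it lies in $U_k\times_\omega Q$, for some $k\geq 1$. If $k\geq 2$, then $\omega$ takes values in $U_{k-1}$, so $u$ is a 1-cocycle modulo $U_{k-1}$. By (b) and the claim, there is $d\in U_k$ such that $u(h)+d-hd\in U_{k-1}$, for all $h\in\Delta$. In other words, $d\Delta d^{-1}\subset U_{k-1}\times_\omega Q$. This conjugation does not change the image in $Q$. Repeating it, we may assume that $k=1$.

Let $\overline u(h)$ be the $\overline Z$-component of $u(h)$, and view $\kappa$ and $\omega$ as functions on $\Delta$ and $\Delta\times\Delta$. Then $\overline u(hh')=\overline u(h)+h\overline u(h')+\omega(h,h')$. So $\overline u+\kappa$ is a 1-cocycle with values in $\Bbb F_p[Q\times Q]$. By Lemma 1.3, $\overline u(h)+\kappa(h)=hd-d$, for some $d$ and all $h$.

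Applying $\partial$, we find that $1-\partial d\in\Bbb F_p[Q]$ is $\Delta$-invariant. Hence it is zero. But its coefficients add up to $1$, a contradiction.

\vskip 0.05in
\noindent
(3) If $u\in U_k\setminus U_{k-1}$, then $u$ has non-zero image in $U_k/U_{k-1}$. By (a) and (b), this quotient lies in a permutation module over a $Q$-set with infinite orbits. So $Qu$ is infinite.

The elements $(q',q')$, with $q'\in Q$, span a copy of $\Bbb F_p[Q]$ in $\overline Z\subset U$. On this copy, $1-q$ has infinite image.

Lastly, if $e\neq 0$, then $e\notin p^jE$, for some $j$. By (b), $p^{k-j}(e\otimes p^{-k})=e\otimes p^{-j}\neq 0$, for all $k\geq j$. So the elements $e\otimes p^{-k}$ have unbounded orders.\hfill$\blacksquare$

\head \S {3. Two extensions with the same cocycle.}\endhead

In this section we define the groups $\Sigma$ and $\Lambda$, and determine their behavior with respect to property (T). The following notation stays in force until the end of the paper.

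\vskip 0.05in
$\bullet$ Let $p=5$, $R=\Bbb Z[1/p]$ and $G=SO_5(R)$. Let $K=I+pM_3(\Bbb Z_p)$, a compact open subgroup of $GL_3(\Bbb Z_p)$, and let $S=SL_3(\Bbb Z)\cap K$. Given a Kazhdan group $H$, put $Q=G\times S\times H$. This is a Kazhdan group. We denote the first two coordinates of $q\in Q$ by $g_q$ and $s_q$.

\vskip 0.03in
$\bullet$ Fix a free subgroup $F<S$ of infinite rank, and let $E,x,U,\omega$ be given by Theorem 2.1. Note that $U$ is a $\Bbb Z_p$-module through its second tensor factor.

\vskip 0.03in
$\bullet$ Let $W=(E\otimes R)^5$ and $C=U^3$, both viewed as spaces of row vectors. We write $q(w)$ and $q(c)$ for the entrywise action of $q\in Q$ coming from $E$. Let $V=M_{5\times 3}(\Bbb Q_p)$ and $T=M_{5\times 3}(R)\subset V$.

\vskip 0.03in
$\bullet$ The formula $(e\otimes r)a=e\otimes(ra+\Bbb Z_p)$ defines a biadditive map $(E\otimes R)\times\Bbb Q_p\to U$. Matrix multiplication then gives a biadditive map $W\times V\ni(w,v)\mapsto wv\in C$. For $m\in M_5(R)$, $\chi\in M_3(\Bbb Z_p)$ and $q\in Q$, we have
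$$(wm)v=w(mv),\qquad (wv)\chi=w(v\chi),\qquad q(wv)=q(w)v.\tag c$$

Let $\widetilde N=W\times C\times V$ be the 2-step nilpotent group with law
$$(w,c,v)(w',c',v')=(w+w',\;c+c'+w'v,\;v+v').$$
We regard $W$, $C$ and $V$ as subgroups of $\widetilde N$. The subgroup $C$ is central, and conjugation by $v\in V$ sends $(w,c,0)$ to $(w,c+wv,0)$.

By (c), the formulas
$$\alpha_q(w,c,v)=(q(w)g_q^{-1},\;q(c),\;g_qv),\qquad (w,c,v)^\chi=(w,\;c\chi,\;v\chi)$$
define a left action of $Q$ and a right action of $K$ by automorphisms of $\widetilde N$. These actions commute. Hence
$$\beta_q(n)=\alpha_q(n)^{s_q^{-1}}$$
is a second action of $Q$. Both $\alpha$ and $\beta$ preserve the countable subgroup $N=W\times C\times T$.

We view $\omega$ as the $C$-valued map $(\omega,0,0)$. Since $p\omega=0$, its values are fixed by $K$. Thus $\omega$ is a cocycle both for $\alpha$ and for $\beta$, and we can define
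$$\widetilde\Sigma=\widetilde N\times_{\alpha,\omega}Q,\qquad\Sigma=N\times_{\alpha,\omega}Q,\qquad\Lambda=N\times_{\beta,\omega}Q.$$
The uncountable group $\widetilde\Sigma$ contains $\Sigma$, and plays only an auxiliary role.

\proclaim{3.1 Theorem} (1) Every Kazhdan subgroup of $\Sigma$ is finite.

(2) $\Lambda$ has property (T).

(3) $\Lambda$ is ICC.
\endproclaim

For part (2) we need to produce arbitrary denominators with a bounded number of elements of $G$.

\proclaim{3.2 Lemma} For every $k\geq 1$, there exist $g_1,\dots,g_{81}\in G$ and $a_1,\dots,a_{81}\in M_5(\Bbb Z)$ such that
$$p^{-k}I=\sum_jg_ja_j=\sum_ja_j^{\top}g_j^{-1}.$$
\endproclaim
{\it Proof.} The entries of matrices in $G$ lie in $[-1,1]$ and $G$ is infinite, so these entries have unbounded denominators. Choose $g\in G$ with a column $u$ having an entry $u_i=ap^{-l}$, where $l\geq k$ and $a$ is an integer prime to $p$.

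Let $D$ be the group of the $16$ diagonal matrices in $G$ with entries $\pm1$. The five characters $d\mapsto d_{jj}$ of $D$ are distinct. Hence $\sum_{d\in D}d_{ii}\,du=16ap^{-l}e_i$, where $e_i$ is the $i$-th basis vector. As $16a$ is prime to $p$, the group $\Bbb Z^5+\sum_{d\in D}dg\Bbb Z^5$ contains $p^{-k}e_i$.

The matrix $\pi$ of a $5$-cycle belongs to $G$, and we get
$$p^{-k}\Bbb Z^5\subset\Bbb Z^5+\sum_{m=0}^4\sum_{d\in D}\pi^mdg\,\Bbb Z^5.$$
Decomposing each column of $p^{-k}I$ along these $81$ summands gives the first equality. The second is its transpose.\hfill$\blacksquare$

\vskip 0.1in
\noindent
{\it Proof of Theorem 3.1.} (1) Let $\Delta<\Sigma$ be a Kazhdan subgroup. The group $\widetilde\Sigma$ acts on $V$, with $((w,c,v),q)$ acting by $r\mapsto g_qr+v$. For elements of $\Sigma$, the same formula defines an affine isometric action on the Euclidean space $M_{5\times 3}(\Bbb R)$.

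So $\Delta$ fixes a point of $M_{5\times3}(\Bbb R)$. The fixed points are the solutions of a linear system with rational coefficients. Therefore $\Delta$ fixes some $v_0\in M_{5\times 3}(\Bbb Q)\subset V$.

The subgroup $v_0^{-1}\Delta v_0$ of $\widetilde\Sigma$ then fixes $0\in V$, which means that it lies in $(W\times C)\times_{\alpha,\omega}Q$. Since $\alpha$ acts entrywise on $C$, the map $((w,c,0),q)\mapsto(c_1,q)$ is a homomorphism from this group to $U\times_\omega Q$. By Theorem 2.1(2), $\Delta$ has finite image in $Q$. So $\Delta$ is virtually nilpotent, and hence finite.

\vskip 0.05in
\noindent
(2) The subgroup $A=W\times C\times\{0\}$ is abelian and normal in $\Lambda$. The quotient is
$$\overline\Lambda=T\rtimes Q,\qquad\text{where } q\cdot t=g_q\,t\,s_q^{-1}.$$

Firstly, we show that $\overline\Lambda$ is Kazhdan. The integer matrices supported on a given row generate, together with $S$, a copy of a finite index subgroup of $\Bbb Z^3\rtimes SL_3(\Bbb Z)$. Hence $T_0=M_{5\times3}(\Bbb Z)$ has relative property (T) in $\overline\Lambda$. So does $GT_0G$, because $G$ is Kazhdan.

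Any $t\in T$ can be written as $p^{-k}t_0$, with $t_0\in T_0$. By Lemma 3.2, $t=\sum_jg_j(a_jt_0)$. Thus $T\subset(GT_0G)^{81}$. As $\overline\Lambda=TQ$ and $Q$ is Kazhdan, so is $\overline\Lambda$.

Secondly, we show that $W$ has relative property (T) in $\Lambda$. For $1\leq i\leq5$, let $x_i\in W$ have $x\otimes 1$ in position $i$ and zeros elsewhere. By Theorem 1.2, the set
$$Y=\{\pm\beta_q(x_i)\mid q\in Q,\ 1\leq i\leq 5\}$$
has relative property (T) in $\Lambda$.

Let $W_0\subset W$ consist of the vectors whose entries have the form $pe\otimes 1$, with $e\in E$. For $f\in F$ and $w\in W$ we have $\beta_f(w)=f(w)$. So by Theorem 2.1(1), every element of $W_0$ has the form $\sum_{i=1}^5(\beta_{f_i}(x_i)-x_i)$, with $f_i\in F$. It is thus a sum of $10$ elements of $Y$.

Now write an arbitrary $w\in W$ as $p^{-k}w_0$, with $w_0\in W_0$. Lemma 3.2 gives
$$w=\sum_j(w_0a_j^{\top})g_j^{-1}=\sum_j\beta_{g_j}(w_j),\qquad\text{where } w_j=g_j^{-1}(w_0a_j^{\top})\in W_0.$$
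In the definition of $w_j$, the element $g_j^{-1}\in Q$ acts entrywise. Since $Y$ is $\beta$-invariant, $w$ is a sum of $810$ elements of $Y$. This proves our assertion about $W$.

Finally, let $t_1\in T$ be the matrix whose first three rows form the identity matrix and whose last two rows vanish. The map $w\mapsto wt_1$ sends $W$ onto $C$, because $R$ maps onto $\Bbb Q_p/\Bbb Z_p$. As $wt_1$ is the commutator of $t_1$ and $w$ in $N$, we get $C\subset t_1Wt_1^{-1}W$. So $A$ has relative property (T) in $\Lambda$, and $\Lambda$ is Kazhdan.

\vskip 0.05in
\noindent
(3) Let $\lambda=((w,c,t),q)\neq 1$. We use Theorem 2.1(3) in three of the four cases below.

If $q\neq 1$, conjugation by $(u,0,0)\in C$, with $u\in U_1$, multiplies $\lambda$ by $((1-q)u,0,0)$. The proof of Theorem 2.1(3) shows that $(1-q)U_1$ is already infinite.

If $q=1$ and $t\neq 0$, then the image of $\lambda$ in $\overline\Lambda$ has the infinitely many conjugates $ts^{-1}$, with $s\in S$.

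If $q=1$, $t=0$ and $w\neq 0$, then $\lambda$ is conjugate to $(w,c+wt',0)$, for all $t'\in T$. Taking for $t'$ the multiples by $p^{-k}$ of a suitable matrix unit gives infinitely many conjugates.

In the remaining case, $\lambda=c\in C\setminus\{0\}$. Choose $k$ with $p^kc=0$. The elements $q'\in Q$ with $s_{q'}\equiv I$ modulo $p^k$ form a subgroup of finite index, and satisfy $\beta_{q'}(c)=q'(c)$. So $c$ has infinitely many conjugates.\hfill$\blacksquare$

\head \S {4. The embedding.}\endhead

We now embed the algebra of $\Lambda$ into matrices over the algebra of an extension of $\Sigma$ by a solvable group. We write $\tau$ for the canonical trace of a group von Neumann algebra, and Tr for the non-normalized trace on matrices.

\proclaim{4.1 Theorem} There exist a countable group $\Gamma_1$ which maps onto $\Sigma$ with solvable kernel, an integer $m\geq 1$, and elements $v_\lambda\in M_m(C^*_r(\Gamma_1))$, for $\lambda\in\Lambda$, such that
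$$v_\lambda v_\mu=v_{\lambda\mu},\qquad v_\lambda^*=v_{\lambda^{-1}},\qquad(\text{\rm Tr}\otimes\tau)(v_\lambda)=p^{-9}\delta_{\lambda,1},\qquad\forall\lambda,\mu\in\Lambda.$$
\endproclaim

The starting point is that $\alpha$ and $\beta$ become conjugate over the action of $S$ on $K$ by left multiplication.

\proclaim{4.2 Lemma} For $\lambda=(n,q)\in\Lambda$ and $\chi\in K$, let $\Phi(\lambda,\chi)=(n^{s_q\chi},q)\in\widetilde\Sigma$. Then, for all $\mu=(n',q')\in\Lambda$,
$$\Phi(\lambda\mu,\chi)=\Phi(\lambda,s_{q'}\chi)\,\Phi(\mu,\chi).$$
\endproclaim
{\it Proof.} Put $s=s_q$ and $s'=s_{q'}$. Since $ss'\chi\in K$ fixes the values of $\omega$, the first coordinate of the left hand side is
$$\big(n\;\alpha_q(n')^{s^{-1}}\,\omega(q,q')\big)^{ss'\chi}=n^{ss'\chi}\;\alpha_q({n'}^{s'\chi})\;\omega(q,q').$$
This is the first coordinate of the right hand side.\hfill$\blacksquare$
\vskip 0.05in

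The cocycle $\Phi$ does not take values in $\Sigma$, since its $V$-coordinate is in general irrational. We correct this by letting that coordinate translate a solenoid.

\vskip 0.05in
\noindent
{\it Proof of Theorem 4.1.} Embedded diagonally, $T$ is a discrete cocompact subgroup of $M_{5\times3}(\Bbb R)\times V$. Let $\Bbb S$ be the quotient, and write $[r,z]\in\Bbb S$ for the class of $(r,z)$. Then
$$X=\Bbb S\times M_3(\Bbb Z_p)$$
is a compact metrizable abelian group under addition. For $(t,q)\in\overline\Lambda$, set
$$(t,q)\cdot([r,z],\chi)=([g_qr,\;g_qz+ts_q\chi],\;s_q\chi).\tag d$$
This is well defined because $g_qT=T$. It is an action of $\overline\Lambda$ because
$$g_q(t's_{q'}\chi)+ts_qs_{q'}\chi=(t+g_qt's_q^{-1})s_{qq'}\chi.$$
The right hand side of (d) is additive in $(r,z,\chi)$. So $\overline\Lambda$ acts by continuous {\it automorphisms} of $X$. The compact open subset $X_0=\Bbb S\times K$ is invariant and has Haar measure $p^{-9}$.

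Let $\Gamma_0<\Sigma\times\overline\Lambda$ be the group of pairs whose two coordinates have the same image in $Q$. Both $\Gamma_0$ and $\Lambda$ act on $X$ through $\overline\Lambda$. Define
$$\Gamma_1=\widehat X\rtimes\Gamma_0,$$
where $\widehat X$ is the countable dual group of $X$. The natural map $\Gamma_1\to\Sigma$ is onto, and its kernel $\widehat X\rtimes T$ is solvable.

The Fourier transform identifies $C^*_r(\Gamma_1)$ with $C(X)\rtimes_r\Gamma_0$. For $\gamma,\gamma'\in\Gamma_0$ and $f,f'\in C(X)$, we then have
$$(u_\gamma f)(u_{\gamma'}f')=u_{\gamma\gamma'}(f\circ\gamma')f',\qquad\tau(u_\gamma f)=\delta_{\gamma,1}\int_Xf.$$

Next, we construct local cocycles with values in $\Gamma_0$. Cover $X_0$ by finitely many open subsets $O_1,\dots,O_m\subset X_0$ on which the $\Bbb S$-coordinate has continuous lifts
$$(r_i,z_i):O_i\to M_{5\times3}(\Bbb R)\times V.$$
Recall that $V$ is a subgroup of $\widetilde\Sigma$. For $\lambda\in\Lambda$ and a point $y\in O_j\cap\lambda^{-1}O_i$ with second coordinate $\chi$, put
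$$\sigma_{ij}(\lambda,y)=z_i(\lambda y)^{-1}\,\Phi(\lambda,\chi)\,z_j(y)\in\widetilde\Sigma.$$
Let $\theta_{ij}(\lambda,y)=(\sigma_{ij}(\lambda,y),\overline\lambda)$, where $\overline\lambda$ is the image of $\lambda$ in $\overline\Lambda$. By Lemma 4.2,
$$\theta_{ij}(\lambda,\mu y)\,\theta_{jk}(\mu,y)=\theta_{ik}(\lambda\mu,y)\tag e$$
whenever the left hand side is defined.

\vskip 0.05in
\noindent
{\it Claim.} The map $y\mapsto\theta_{ij}(\lambda,y)$ is locally constant and takes values in $\Gamma_0$. Moreover, $\theta_{ii}(\lambda,y)=1$ if and only if $\lambda=1$.
\vskip 0.05in
\noindent
{\it Proof of the claim.} Let $\lambda=((w,c,t),q)$. Multiplying out in $\widetilde\Sigma$, we get
$$\sigma_{ij}(\lambda,y)=\big((w,\;cs_q\chi-w\,z_i(\lambda y),\;b(y)),\;q\big),\tag f$$
where $b(y)=g_qz_j(y)+ts_q\chi-z_i(\lambda y)$.

By (d), the pair $(g_qr_j(y)-r_i(\lambda y),\,b(y))$ is the difference of two lifts of the same point of $\Bbb S$. So it lies in the diagonal copy of $T$. It depends continuously on $y$, and this copy is discrete. Hence $b$ is locally constant with values in $T$. In particular, $\sigma_{ij}(\lambda,y)\in\Sigma$ and $\theta_{ij}(\lambda,y)\in\Gamma_0$.

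The element $c$ is killed by a power of $p$, and the additive map $v\mapsto wv$ vanishes on an open subgroup of $V$. So the $C$-coordinate in (f) is locally constant as well.

If $\theta_{ii}(\lambda,y)=1$, then $\overline\lambda=1$, so $t=0$ and $q=1$. Now (f) gives $w=0$, and then $c\chi=0$. Since $\chi\in K$ is invertible, $c=0$. The converse is clear.\hfill$\square$
\vskip 0.05in

Choose non-negative functions $\phi_i\in C(X)$, with supports contained in $O_i$, such that $\sum_i\phi_i^2=1_{X_0}$. For $\gamma\in\Gamma_0$, let
$$f^{\lambda}_{ij,\gamma}(y)=\cases\phi_i(\lambda y)\phi_j(y),&\text{if } y\in O_j\cap\lambda^{-1}O_i\text{ and }\theta_{ij}(\lambda,y)=\gamma,\\ 0,&\text{otherwise.}\endcases$$
The function $y\mapsto\phi_i(\lambda y)\phi_j(y)$ has compact support inside $O_j\cap\lambda^{-1}O_i$. So by the claim, the functions $f^\lambda_{ij,\gamma}$ are continuous, and for fixed $\lambda$ only finitely many are non-zero. We define $v_\lambda\in M_m(C(X)\rtimes_r\Gamma_0)$ by
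$$(v_\lambda)_{ij}=\sum_{\gamma\in\Gamma_0}u_\gamma f^\lambda_{ij,\gamma}.$$

Note that $\theta_{jk}(\mu,y)$ acts on $X$ in the same way as $\mu$. Using (e), we see that the coefficient of $u_\gamma$ in $(v_\lambda v_\mu)_{ik}$ vanishes at $y$ unless $\theta_{ik}(\lambda\mu,y)$ is defined and equal to $\gamma$. In that case its value is
$$\sum_j\phi_i(\lambda\mu y)\,\phi_j(\mu y)^2\,\phi_k(y)=\phi_i(\lambda\mu y)\,\phi_k(y).$$
Thus $v_\lambda v_\mu=v_{\lambda\mu}$. Similarly, (e) gives $\theta_{ij}(\lambda,y)^{-1}=\theta_{ji}(\lambda^{-1},\lambda y)$, whence $v_\lambda^*=v_{\lambda^{-1}}$.

Finally, $(\text{Tr}\otimes\tau)(v_\lambda)=\sum_i\int_Xf^\lambda_{ii,1}$. By the claim, this is $0$ if $\lambda\neq 1$. If $\lambda=1$, it equals $\int_X\sum_i\phi_i^2=p^{-9}$.\hfill$\blacksquare$

\vskip 0.1in
\noindent
{\it Proof of Theorem 0.1.} By Theorem 3.1, $\Lambda$ is an infinite ICC Kazhdan group, hence finitely generated. It maps onto $Q$, and so onto $H$. This gives (1).

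Let $\Gamma_1$, $m$ and $v_\lambda$ be as in Theorem 4.1. By Theorem 3.1(1) and Lemma 1.4(1), the group $\Gamma_2=\Gamma_1\times\text{Sym}(m+1)$ belongs to $\Cal C$. By Lemma 1.4(2), it embeds into an infinite, finitely generated ICC group $\Gamma\in\Cal C$. This gives (2).

The map $\lambda\mapsto v_\lambda$ extends linearly to a $*$-homomorphism on $\Bbb C\Lambda$, which multiplies the canonical trace by $p^{-9}$. Since the traces involved are faithful, it extends to embeddings
$$C^*_r(\Lambda)\hookrightarrow M_m(C^*_r(\Gamma_1)),\qquad L\Lambda\hookrightarrow v_1M_m(L\Gamma_1)v_1,$$
the second of which is normal and unital.

The algebra $M_m(\Bbb C)$ is a direct summand of the group algebra of $\text{Sym}(m+1)$. Hence $M_m(C^*_r(\Gamma_1))\subset C^*_r(\Gamma_2)\subset C^*_r(\Gamma)$, which proves the assertion about C$^*$-algebras.

As $L\Gamma$ is a II$_1$ factor and $(\text{Tr}\otimes\tau)(v_1)=p^{-9}$, the factor $P=v_1M_m(L\Gamma)v_1$ satisfies $M_{p^9}(P)\cong L\Gamma$. Since $P$ contains $L\Lambda$ unitally, so does $L\Gamma$. This completes the proof of (3).\hfill$\blacksquare$

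\vskip 0.1in
\noindent
{\bf 4.3 Remarks.} (1) Let $\Gamma'=\bigoplus_{\Bbb N}\Gamma$ and $\Gamma''=\Lambda\times\Gamma'$. Each of the II$_1$ factors $L\Gamma'$ and $L\Gamma''$ embeds into the other. Yet $\Gamma'$ has no infinite Kazhdan subgroup, while $\Gamma''$ has one as a direct factor. We do not know whether two groups with {\it isomorphic} von Neumann algebras can differ in this way.

\vskip 0.03in
\noindent
(2) The group $\Gamma$ does have infinite subgroups with {\it relative} property (T). For example, $\Gamma_0$ contains a copy of $(W\times C)\times_{\alpha,\omega}Q$, in which $W$ has relative property (T) by the proof of Theorem 3.1(2). We leave open whether a property (T) subfactor of $L\Gamma$ always forces $\Gamma$ to have such a subgroup.

\head References\endhead
\item {[BHV08]} B. Bekka, P. de la Harpe, A. Valette: {\it Kazhdan's property (T)}, New Mathematical Monographs 11, Cambridge University Press, 2008.
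\item {[CI11]} I. Chifan, A. Ioana: {\it On relative property (T) and Haagerup's property}, Trans. Amer. Math. Soc. {\bf 363} (2011), 6407--6420; arXiv:0906.5363.
\item {[CJ85]} A. Connes, V.F.R. Jones: {\it Property T for von Neumann algebras}, Bull. London Math. Soc. {\bf 17} (1985), 57--62.
\item {[Co06]} Y. de Cornulier: {\it Relative Kazhdan property}, Ann. Sci. \'Ecole Norm. Sup. {\bf 39} (2006), 301--333.
\item {[HNN49]} G. Higman, B.H. Neumann, H. Neumann: {\it Embedding theorems for groups}, J. London Math. Soc. {\bf 24} (1949), 247--254.
\item {[Io07]} A. Ioana: {\it Rigidity results for wreath product II$_1$ factors}, J. Funct. Anal. {\bf 252} (2007), 763--791.
\item {[IPP08]} A. Ioana, J. Peterson, S. Popa: {\it Amalgamated free products of weakly rigid factors and calculation of their symmetry groups}, Acta Math. {\bf 200} (2008), 85--153.
\item {[Ma80]} G. Margulis: {\it Some remarks on invariant means}, Monatsh. Math. {\bf 90} (1980), 233--235.
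\item {[NR98]} G. Niblo, M. Roller: {\it Groups acting on cubes and Kazhdan's property (T)}, Proc. Amer. Math. Soc. {\bf 126} (1998), 693--699.
\item {[Po06a]} S. Popa: {\it On a class of type II$_1$ factors with Betti numbers invariants}, Ann. of Math. (2) {\bf 163} (2006), 809--899.
\item {[Po06b]} S. Popa: {\it Strong rigidity of II$_1$ factors arising from malleable actions of w-rigid groups I}, Invent. Math. {\bf 165} (2006), 369--408.
\item {[PV11]} S. Popa, S. Vaes: {\it Cocycle and orbit superrigidity for lattices in $SL(n,\Bbb R)$ acting on homogeneous spaces}, in Geometry, rigidity, and group actions, Univ. Chicago Press, 2011, 419--451.
\item {[Ri82]} M. Rieffel: {\it Applications of strong Morita equivalence to transformation group C$^*$-algebras}, Proc. Sympos. Pure Math. {\bf 38}, Part 1 (1982), 299--310.
\item {[Sh99]} Y. Shalom: {\it Bounded generation and Kazhdan's property (T)}, Publ. Math. IH\'ES {\bf 90} (1999), 145--168.
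\item {[Wa82]} Y. Watatani: {\it Property T of Kazhdan implies property FA of Serre}, Math. Japon. {\bf 27} (1982), 97--103.

\enddocument
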